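\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\dbar}{\bar\partial}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Quasicircles, conformal welding, and the corona theorem]
{Quasicircles, conformal welding, and\\ the corona theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

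\begin{abstract}
We prove the corona theorem for the complement of an arbitrary closed subset of a
quasicircle whose conformal welding is at Teichm\"uller distance less than
$\frac12\log 3$ from the BMO Teichm\"uller space. Thus the theorem of Garnett and
Jones on Denjoy domains persists on an open subset of the universal Teichm\"uller
space. This set contains all Bishop--Jones curves, all asymptotically conformal
curves, and snowflakes whose two harmonic measures are mutually singular. The
bounds for the solutions do not depend on the closed subset. In the proof, a
martingale of Hankel forms takes the place of reflection and of Carleson measures.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a quasicircle passing through $\infty$, and let $G_+$ and $G_-$ be
Riemann mappings, fixing $\infty$, of the upper and the lower half-plane onto its
two sides $\Omega_+$ and $\Omega_-$. The conformal welding
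$\vartheta=G_-^{-1}\circ G_+$ is a quasisymmetric homeomorphism of $\mathbb R$ and
represents $\Gamma$ in the universal Teichm\"uller space $T$. The strongly
quasisymmetric weldings form the BMO Teichm\"uller space $T_b$ of Astala and
Zinsmeister \cite{AZ}. Its curves are the quasicircles satisfying the
Bishop--Jones condition \cite{BJ}, and the chord-arc curves are among them.

Wei and Matsuzaki \cite{WM} described these curves as the images of BMO embeddings
$\gamma$ of the line. Building on the work of Semmes \cite{Se}, they showed that
$\log\gamma'$ is a biholomorphic coordinate on the chord-arc part. One purpose of
such a deformation theory is to carry function theory over from the line to curves,
and this has succeeded for objects measured in BMO or in $L^2$. In this paper, we
consider the basic question measured in the supremum norm.

We say that the \emph{corona theorem} holds on a domain $\Omega$ if, for all
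holomorphic functions $f_1,\dots,f_m$ with
\begin{equation}\label{data}
0<\delta\le\max_j|f_j(z)|\le 1\qquad(z\in\Omega),
\end{equation}
there are $g_1,\dots,g_m\in H^\infty(\Omega)$ with $\sum f_jg_j=1$. Equivalently,
$\Omega$ is dense in the maximal ideal space of $H^\infty(\Omega)$. Carleson
\cite{C1} proved this for the disk, and Cole showed that it fails on some Riemann
surfaces (see \cite[Chapter 4]{Gam}). After Carleson \cite{C2} had treated
homogeneous sets (see also Jones and Marshall \cite{JM}), Garnett and Jones \cite{GJ}
proved it for $\mathbb C\setminus E$, where $E$ is any closed subset of
$\mathbb R$. Their proof relies on the symmetry $f(z)\mapsto\overline{f(\bar z)}$,
which is lost when the line is deformed.

The published extensions known to us require smoothness of the curve or thickness
of the set. Moore \cite{Mo} treated subsets of $C^{1+\alpha}$ curves, and
Enr\'{\i}quez-Salamanca and Gonz\'alez \cite{EG} used quasiconformal mappings to
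treat subsets of certain other smooth curves. NewDelman \cite{Ne} treated
homogeneous subsets of Lipschitz graphs, and Handy \cite{Ha} certain square Cantor
sets. We assume nothing about the set, and we ask of the curve only that its two
harmonic measures be not extremely singular to each other.

\begin{definition}
A quasicircle $\Gamma$ with welding $\vartheta$ is \emph{balanced} if there are
$\varepsilon\in(0,1)$ and $N_*$ with the following property. For every integer
$N\ge N_*$, every bounded interval $I\subset\mathbb R$ contains $N$ disjoint open
intervals $J$ such that
\[
|J|\ge N^{-2+\varepsilon}|I|\quad\text{and}\quad
|\vartheta(J)|\ge N^{-2+\varepsilon}|\vartheta(I)|.
\]
\end{definition}

\begin{theorem}\label{main}
Let $\Gamma$ be a balanced quasicircle and $E$ a proper closed subset of
$\Gamma\cap\mathbb C$. Then the corona theorem holds on $\mathbb C\setminus E$. The
solutions have bounds depending only on $m$, $\delta$, $\varepsilon$, $N_*$ and the
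quasicircle constant of $\Gamma$.
\end{theorem}

The hypothesis holds on a uniform neighborhood of $T_b$ in $T$ (see Proposition
\ref{ball}). This gives the following.

\begin{corollary}\label{cor}
The corona theorem holds on the complement of every proper closed subset of a
quasicircle whose welding is at Teichm\"uller distance less than $\frac12\log3$
from $T_b$. In particular, this is true for
\begin{enumerate}
\item the image of any BMO embedding, that is, any Bishop--Jones quasicircle;
\item the image of $\mathbb R$ under any $K$-quasiconformal homeomorphism of
$\mathbb C$ with $K<\sqrt3$;
\item any asymptotically conformal Jordan curve.
\end{enumerate}
\end{corollary}

Lipschitz graphs and chord-arc curves fall under (1), but the curves in (1) need not
be rectifiable \cite{Bi}. Case (2) says that the Garnett--Jones theorem is stable
under all small quasiconformal deformations. It includes snowflakes with small
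angles. These have no rectifiable subarc, and their two harmonic measures are
mutually singular \cite{BCGJ}. We do not know whether Theorem \ref{main} holds for
every quasicircle.

On a snowflake, the two sides have no common notion of Carleson measure. The
following estimate takes the place of the Carleson embedding theorem (see Theorem
\ref{two} for the precise form).

\begin{theorem}\label{key}
Let $\Omega=\mathbb C\setminus E$ be as in Theorem \ref{main}, let $f$ be
holomorphic on $\Omega$ with $|f|\le1$, and let $h\in C_c^\infty(\Omega)$. To each
square $Q$ near $\Gamma$ in a $b$-adic grid, one can attach a monic polynomial
$p_Q$ of bounded degree so that
\[
\sum_Q\frac1{\ell(Q)}\int_{2Q}|p_Q(f)\,h|\le C\int|\dbar h|.
\]
The zeros of $p_Q$ are close to two values of $f$, one taken on each side of
$\Gamma$.
\end{theorem}

The proof starts from the identity $\dbar(P(f)h)=P(f)\dbar h$ for polynomials $P$.
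The local averages of these measures form an $L^1$-bounded martingale of Hankel
forms. Hence every norm of this martingale has a summable gain of convexity, and
where the gain is small, many of the functions $P(f)h$ are almost holomorphic. This
leads to an estimate with a logarithmic loss that is valid on every plane domain
(Theorem \ref{general}). On a quasicircle, the logarithm of the local oscillation of
$f$ obeys a Harnack inequality, and this absorbs the loss.

Several ingredients have antecedents. Following a flux through nested squares goes
back at least to Garnett \cite{Ga}. Dividing the steps of a martingale according to
their gain of convexity is a device used by Ayoush, Stolyarov and Wojciechowski
\cite{ASW}. The role of the rank of a Hankel form is suggested by Kronecker's
theorem. Lemma \ref{cauchy} is a form of Vitushkin's localization, and Lemma
\ref{domar} is modeled on Domar's proof \cite{Do} of Levinson's $\log\log$ theorem.

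\medskip
The paper is organized as follows. Section 2 collects facts on quasidisks,
superharmonic functions and symmetric forms, and deduces Corollary \ref{cor} from
Theorem \ref{main}. The martingale is introduced in Section 3. Section 4 contains
the estimate for general domains. The geometry of $\Gamma$ enters in Section 5,
where Theorem \ref{key} is proved. In Section 6, we solve the Bezout equation by
duality and a stopping time argument.

\section{Preliminaries}

We write $A\lesssim B$ for $A\le CB$. Constants may depend on the constants of
$\Gamma$ and on fixed parameters, such as degrees of polynomials and the base $b$ of
the grid. They never depend on $E$, $f$, $h$ or the square under consideration.
Constants appearing as powers, as in $b^C$, $N^C$ or $u^c$, depend on the constants
of $\Gamma$ only. Integrals over plane sets are taken with respect to area.

\subsection{Quasidisks}
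The following facts are standard (see \cite{AIM,GH}). The map $G_+$ extends to a
quasiconformal homeomorphism of $\mathbb C$. This extension is quasisymmetric, and
hence bi-H\"older on each disk after normalization. The curve $\Gamma$ is porous,
so every disk $V$ satisfies
\begin{equation}\label{porous}
|\{z\in V:\dist(z,\Gamma)\le s\diam V\}|\lesssim s^c|V|.
\end{equation}
The domains $\Omega_\pm$ are uniform. The hyperbolic distance between $z$ and $z'$
in $\Omega_\pm$ is at most
\begin{equation}\label{uniform}
C\log\left(2+\frac{|z-z'|}{\min\{\dist(z,\Gamma),\dist(z',\Gamma)\}}\right),
\end{equation}
and every point $z$ of a hyperbolic geodesic with endpoints $z_0,z_1$ satisfies
$\dist(z,\Gamma)\gtrsim\min_i|z-z_i|$.

\subsection{Superharmonic functions}

\begin{lemma}\label{super}
Let $v\ge0$ be superharmonic on $\Omega_\pm$, and let $v(z_0)\le u$.
\begin{enumerate}
\item The endpoints of the geodesic rays from $z_0$ that meet $\{v>\lambda\}$ form
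a set of harmonic measure at most $Cu/\lambda$ at $z_0$.
\item Let $z$ be within hyperbolic distance $\rho$ of $z_0$, and let $V$ be the disk
with center $z$ and radius $\frac12\dist(z,\Gamma)$. Then
\[
|V\cap\{v>t\}|\lesssim\exp(-ce^{-C\rho}t/u)\,|V|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $v\ge\lambda$ on a compact set, then the harmonic measure of this set at $z_0$ is
at most $u/\lambda$. Thus (1) follows from Hall's lemma, which says that the
harmonic measure at $0$ of a compact subset of the unit disk is at least a constant
times the length of its radial projection (see \cite{MS}). The same observation
gives $\inf_Vv\le u'=Ce^{C\rho}u$. By the Riesz representation and the Harnack
inequality, $v$ is bounded on $V$ by $Cu'$ plus the Green potential of a measure of
mass at most $Cu'$. Jensen's inequality shows that the mean of $\exp(cv/u')$ over
$V$ is bounded, which gives (2).
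\end{proof}

\subsection{Symmetric forms}
Let $H$ be a complex symmetric bilinear form on an $N$-dimensional Hilbert space. By
Takagi's theorem (see \cite{HJ}), there is an orthonormal basis, called a
\emph{Takagi basis}, in which $H$ is diagonal with entries
$\sigma_1\ge\dots\ge\sigma_N\ge0$. For $r\ge1$, the sum $\sigma_1+\dots+\sigma_r$
is a norm of $H$, the Ky Fan norm. For $r=N$ it is the trace norm $\|H\|_1$. The
trace norm of a block matrix is at least the sum of the trace norms of its diagonal
blocks.

\begin{lemma}\label{polar}
Let $Y$ and $U$ be matrices of the same size with $UU^*=I$. Put $Z=(YY^*)^{1/2}$ and
$y=\|Y\|_1-\re\tr(YU^*)$. For unit vectors $\xi$ and $e$, and for
$q=\langle Ze,e\rangle$, we have
\[
|\langle(Y-ZU)\xi,e\rangle|\le(2yq)^{1/2},\qquad
q\le2\re\langle YU^*e,e\rangle+2y.
\]
If $Y$ is symmetric and $U=I$, then
\begin{equation}\label{positive}
|\xi^{\sf T}Y\xi|+|\xi^{\sf T}Y\bar\xi|\le5\re(\xi^{\sf T}Y\bar\xi)+6y.
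\end{equation}
\end{lemma}

\begin{proof}
Write $Y=ZV$ with $VV^*=I$. Then $2y$ is the square of the Hilbert--Schmidt norm of
$Z^{1/2}(V-U)$, which gives the first inequality. The second follows by taking
$\xi=U^*e$ and using $(2yq)^{1/2}\le y+q/2$. For \eqref{positive}, take
$e=\bar\xi$. Takagi's theorem gives $Y=\sum\sigma_lw_lw_l^{\sf T}$ with orthonormal
$w_l$, so $|\xi^{\sf T}Y\xi|\le\sum\sigma_l|w_l^{\sf T}\xi|^2=q$. Moreover,
$\xi^{\sf T}Y\bar\xi=\langle Ye,e\rangle$ has modulus at most $\frac32q+y$.
\end{proof}

Any $k$ quadratic forms on a complex vector space of dimension greater than $k$ have
a nontrivial common zero. Applying this to successive orthogonal complements, we
obtain the following.

\begin{lemma}\label{quadric}
Any $k$ quadratic forms on a $d$-dimensional complex Hilbert space, $d>k$, have
$d-k$ orthonormal common zeros.
\end{lemma}

\subsection{Balanced quasicircles}

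\begin{proposition}\label{ball}
Suppose that $\vartheta=\vartheta_1\circ\vartheta_0$, where $\vartheta_0$ is
strongly quasisymmetric and $\vartheta_1$ has a $K$-quasiconformal extension to the
upper half-plane with $K<3$. Then $\Gamma$ is balanced.
\end{proposition}

\begin{proof}
Fix $a$ with $(K+1)/2<a<2$. Divide $I$ into $4N$ intervals $J$ whose images under
$\vartheta_0$ have equal lengths. Those with $|J|<c|I|/N$ have total length at most
$4c|I|$. Since $\vartheta_0'$ is an $A_\infty$-weight, there are at most $N$ of them
if $c$ is small.

Suppose that $N$ of the intervals satisfy $|\vartheta(J)|<N^{-a}|\vartheta(I)|$.
Extend $\vartheta_1$ to $\mathbb C$ by reflection, and normalize so that
$\vartheta_0(I)=\vartheta(I)=[0,1]$. The disks with diameters $\vartheta_0(J)$ have
total area comparable to $1/N$, and their images have total area
$\lesssim N^{1-2a}$. By Astala's theorem \cite{As},
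$|\vartheta_1^{-1}(X)|\lesssim|X|^{1/K}$ for subsets $X$ of a fixed disk. Hence
$N^{-1}\lesssim N^{(1-2a)/K}$, which is false for large $N$. Therefore $\Gamma$ is
balanced with $\varepsilon=2-a$.
\end{proof}

This proves the first assertion of Corollary \ref{cor}, and (1) is a special case.
In (2), the welding has a $K^2$-quasiconformal extension. In (3), the welding is a
symmetric homeomorphism of the circle, hence a limit of smooth diffeomorphisms in the
Teichm\"uller metric \cite{GS}. We then send a point of the curve to $\infty$ by a
M\"obius transformation, which does not affect the corona theorem.

\section{Fluxes and Hankel forms}

In this section and the next, $\Omega\subset\mathbb C$ is any domain. We fix
$h\in C_c^\infty(\Omega)$ and put
\[
L=\int|\dbar h|.
\]
After a similarity, we may assume that $h$ is supported in the unit disk
$\mathbb D$. Then $\int|h|\lesssim L$ by the Cauchy formula.

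Let $b$ be a large odd integer. For $k\ge0$, let $\cD_k$ be the family of closed
squares $Q$ with side $\ell(Q)=b^{-k}$ and center $z_Q\in b^{-k}\mathbb Z[i]$, and
put $\cD=\bigcup\cD_k$. Every square is the union of its $b^2$ children. The parent
of $Q$ is denoted by $\hat Q$. The \emph{tent} of $Q$ is
\[
\varphi_Q(z_Q+\ell(Q)(x+iy))=(1-|x|)_+(1-|y|)_+.
\]
It is supported on $2Q$, and it is at least $1/4$ on $Q$ and at least $1/16$ on
$\frac32Q$. The tents of one generation sum to $1$. For $Q\in\cD_k$ and $t\ge0$,
\begin{equation}\label{refine}
\varphi_Q=\sum_{S\in\cD_{k+t}}\varphi_Q(z_S)\varphi_S.
\end{equation}
For a function $y$ on $\cD$, we define
\[
A_ty(Q)=\sum_{S\in\cD_{k+t}}\varphi_Q(z_S)y(S),\qquad
y^\sharp=\sum_{t\ge0}b^{-t/2}A_ty.
\]
Then $A_{s+t}=A_sA_t$ and $\sum_{\cD_k}A_ty=\sum_{\cD_{k+t}}y$. For $y\ge0$, we have
$\sum_\cD y^\sharp\lesssim\sum_\cD y$ and $A_ty^\sharp\le b^{t/2}y^\sharp$.

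For $W\in C_c^\infty(\mathbb C)$, possibly vector-valued, we put
\[
\|W\|_Q=\frac1{\ell(Q)}\int_{2Q}|W|,\qquad
\Lambda_Q(W)=\int\varphi_Q\,\dbar W=-\int W\,\dbar\varphi_Q.
\]
We call $\Lambda_Q(W)$ the \emph{flux} of $W$ at $Q$. It is invariant under $A_t$
and satisfies $|\Lambda_Q(W)|\le\|W\|_Q$. We write $[W]_Q=y^\sharp(Q)$, where
$y(S)=|\Lambda_S(W)|$. This quantity measures how far $W$ is from being holomorphic
near $Q$.

\begin{lemma}\label{cauchy}
$(1)$ If $\chi=\sum_{S\in\cS}\varphi_S$ is a finite sum whose support has diameter
$d$, then
\[
\|\chi W\|_{L^{4/3}}\lesssim
d^{1/2}\Big(\sum_{S\in\cS}[W]_S+\int|W\dbar\chi|\Big).
\]
$(2)$ Fix an integer $M\ge1$. Let $\Pi_Q$ be the orthogonal projection of $L^2(2Q)$
onto the polynomials in $z$ of degree at most $M+1$, and put
$\osc_QW=\|W-\Pi_QW\|_Q$. If $b$ is large in terms of $M$, then
$\osc_QW\le b\|W\|_Q$, and
\[
\osc_SW\le b^{-M-2}\osc_QW+C[W]_Q
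\]
whenever $\ell(S)=\ell(Q)/b$ and $2S\subset\frac54Q$.
\end{lemma}

\begin{proof}
Let $Q\in\cD_k$, and let $g$ have $\frac12$-H\"older seminorm $|g|_{1/2}$ on $2Q$.
The functions $I_t=\sum_{S\in\cD_{k+t}}g(z_S)\varphi_Q(z_S)\varphi_S$ converge
uniformly to $g\varphi_Q$. By \eqref{refine}, $I_{t+1}-I_t$ is a combination of the
tents $\varphi_S$, $S\in\cD_{k+t+1}$, with coefficients at most
$C\varphi_Q(z_S)\ell(S)^{1/2}|g|_{1/2}$. Hence
\begin{equation}\label{holder}
\Big|\int g\varphi_Q\,\dbar W\Big|\lesssim
\big(\sup\nolimits_{2Q}|g|+\ell(Q)^{1/2}|g|_{1/2}\big)[W]_Q.
\end{equation}
If $\psi$ is a unit vector of $L^4$ supported on a set of diameter $d$, then its
Cauchy transform $g$ satisfies $|g|\lesssim d^{1/2}$ and $|g|_{1/2}\lesssim1$. Since
$\int\psi\chi W=-\int g\,\dbar(\chi W)$, we obtain (1).

For (2), take a smooth cutoff $\eta$ equal to $1$ on $\frac43Q$ and supported in
$\frac32Q$, and let $W_1$ be the Cauchy transform of $\eta\,\dbar W$. Duality and
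\eqref{holder}, applied to $g\eta/\varphi_Q$, give $\|W_1\|_Q\lesssim[W]_Q$. The
function $W_2=W-W_1-\Pi_QW$ is holomorphic on $\frac43Q$. Its Taylor polynomial of
degree $M+1$ at $z_S$ approximates it within $C_Mb^{-M-3}\|W_2\|_Q$ in the norm
$\|\cdot\|_S$. Finally, the projections are bounded on $L^1$ by a constant depending
only on $M$.
\end{proof}

Let $f$ be a holomorphic map of $\Omega$ into the closed unit polydisk of
$\mathbb C^m$. Let $\cP$ be the space of polynomials of degree less than $N$ in each
variable, with the norm $|P|$ for which the monomials are orthonormal. The
\emph{Hankel form} of $Q$ is
\[
H_Q(P,P')=\Lambda_Q\big(P(f)P'(f)h\big)=\int\varphi_QP(f)P'(f)\,\dbar h.
\]
It satisfies $A_1H=H$ and $\sum_{\cD_k}\|H_Q\|_1\lesssim L$. Hence, for every norm
$\Phi$ on forms, the \emph{gain} $A_1\Phi(H)-\Phi(H)$ is nonnegative. By
telescoping, its sum over $\cD$ is $\lesssim L$.

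Only finitely many choices of $f$, $N$ and $\Phi$ will occur. We let $\gamma_0(Q)$
be the sum of their gains, to which we add $\|h\|_Q$ if $Q\in\cD_0$, and we put
$\gamma=\gamma_0^\sharp$. Then
\begin{equation}\label{gain}
\sum_{\cD}\gamma\lesssim L.
\end{equation}
An \emph{excess} is a nonnegative function $y(Q)=\Phi(H_Q)-\re\lambda(H_Q)$, where
$\lambda$ is a fixed linear functional. It satisfies
\begin{equation}\label{excess}
A_1y\le y+\gamma_0,\qquad y^\sharp\lesssim y+\gamma.
\end{equation}

\begin{lemma}\label{pinch}
For $R\in\cD$ and a subspace $\cS\subset\cP$, there is an excess $y$ such that
$|H_Q(P,P')|\le y(Q)|P||P'|$ for all $Q\in\cD$ and $P,P'\in\cS$, and
\[
y(R)\lesssim\sup\{|H_R(P,P')|:P\in\cS,\ P'\in\cP,\ |P|=|P'|=1\}.
\]
\end{lemma}

\begin{proof}
Let $(P_l)$ be a Takagi basis for the restriction of $H_R$ to $\cS^\perp$, and put
$y(Q)=\|H_Q\|_1-\re\sum_lH_Q(P_l,P_l)$. This dominates the trace norm of the
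restriction of $H_Q$ to $\cS$. Moreover, $y(R)$ is at most the trace norm of what
remains of $H_R$ when the block $\cS^\perp\times\cS^\perp$ is deleted.
\end{proof}

\section{An estimate valid on every plane domain}

Let $f$ be a nonconstant scalar holomorphic function on $\Omega$ with $|f|\le1$. Put
\[
B_Q(P)=\|P(f)^2h\|_Q,\qquad
a_n(Q)=\min\{B_Q(P):P\text{ monic of degree }n\}.
\]
The minimum is attained by a polynomial with zeros in $\overline{\mathbb D}$, which
we call \emph{extremal}. We have $a_{n+1}\le a_n$. For $n\ge1$, the sum
$\sum_\cD a_n$ is finite, because $f$ is Lipschitz near the support of $h$.

\begin{theorem}\label{general}
Given integers $j\ge0$ and $M\ge4$, there is $n\ge1$ such that the following holds
for all sufficiently large $b$. If $\omega:\cD\to[0,1]$ satisfies
$\omega(Q)\le b^{M-3}\omega(\hat Q)$, then
\[
\sum_\cD a_n\,\omega\lesssim L+\sum_\cD a_j\exp(-\omega^{-1/4}),
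\]
with a constant depending only on $j$, $M$ and $b$.
\end{theorem}

We take
\[
r=4j+2M+7,\quad r_1=r+M+2,\quad N=j+(4M+6)r_1,\quad n=N-1.
\]
Let $\beta_1(Q)\ge\dots\ge\beta_N(Q)$ be the eigenvalues of the Hermitian form $B_Q$
on $\cP$. They are positive unless $h=0$ on $2Q$. The number $\beta_{i+1}$ is
comparable to $a_i$. Indeed, $B_Q(P)\lesssim a_i|P|^2$ on the multiples of an
extremal polynomial, which form a subspace of codimension $i$. On the other hand,
$B_Q(P)\gtrsim a_i|P|^2$ if $\deg P\le i$, as one sees by factoring $P$ and treating
the zeros of modulus greater than $2$ separately.

Let $\cW_Q$ be the span of the eigenvectors with indices greater than $j$. In terms
of the singular values $\sigma_l(Q)$ of $H_Q$, we put
\[
\mu(Q)=\sum_{l>2j}\sigma_l(Q),\qquad\tau(Q)=\sum_{l>r}\sigma_l(Q).
\]
These are differences of Ky Fan norms. Also, $|H_Q(P,P')|^2\le B_Q(P)B_Q(P')$, and
$H_Q$ differs from its compression to $\cW_Q$ by a form of rank at most $2j$. Hence
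\begin{equation}\label{mutau}
|A_1\mu-\mu|\le\gamma_0,\qquad|A_1\tau-\tau|\le\gamma_0,\qquad
\tau\le\mu\le N\beta_{j+1}.
\end{equation}
Similarly $\tau\lesssim a_1$, so $\sum_\cD\tau<\infty$.

\subsection{Flux of high rank}
For integers $i\ge0$, consider the $N\times2N$ matrices
$Y^i_S=[\,H_S,\ e^{-i}\mu(S)I\,]$, and put
\[
\zeta_i=\big|A_1\|Y^i\|_1-\|Y^i\|_1\big|+\gamma_0.
\]
By \eqref{mutau}, $A_1\|Y^i\|_1\ge\|Y^i\|_1-N\gamma_0$. Telescoping gives
$\sum_\cD\zeta_i\lesssim L$ uniformly in $i$.

If $\tau(Q)>0$, let $\kappa=\kappa(Q)$ be the least positive integer with
$N^2\beta_{j+1}(Q)\le e^\kappa\tau(Q)$. For an integer $C_0$ to be chosen, put
\[
t_1=C_0\kappa,\qquad m_t=\max\{1,b^{(t-t_1)/4}\},\qquad
G(Q)=\sum_{i\le\kappa}\sum_{t\ge0}m_t^{-1}A_t\zeta_i(Q).
\]
Since $\kappa^{-4}m_t^{-1}\lesssim(1+i)^{-2}(1+t)^{-2}$ for $i\le\kappa$, we have
\begin{equation}\label{Gsum}
\sum_QG(Q)\kappa(Q)^{-4}\lesssim L.
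\end{equation}
The next lemma shows that flux of high rank cannot persist without a gain.

\begin{lemma}\label{life}
There are constants $C_0$ and $\epsilon_0>0$ such that, if
$G(Q)\le\epsilon_0\tau(Q)$, then $\tau(Q')\le b^{-M}\tau(Q)$ for every child $Q'$ of
$Q$.
\end{lemma}

\begin{proof}
The implicit constants in this proof do not depend on $C_0$ or $\epsilon_0$. Let
$(P_l)$ be a Takagi basis of $H_Q$, and write all matrices in this basis. Put
$\sigma_l=\sigma_l(Q)$ and $\nu(S)=\mu(S)/\mu(Q)$. For $l>2j$, put
$s_l=\max\{\sigma_l,\sigma_{r+1}\}$ and $p_l=P_l/\sqrt{s_l}$. Define
\[
e(S)=\max_{k,l>2j}|H_S(p_k,p_l)-\nu(S)H_Q(p_k,p_l)|.
\]
We first show that
\begin{equation}\label{graded}
A_te(Q)\lesssim\sqrt{\epsilon_0}\,m_t\qquad(t\ge0).
\end{equation}

Fix $2j<k\le l$. Since $e^{-\kappa}\mu(Q)\le\tau(Q)/N\le s_l\le\mu(Q)$, there is
$i\le\kappa$ such that $\theta=e^{-i}\mu(Q)$ lies between $s_l$ and $3s_l$. Write
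$Y_S=Y^i_S$, and let $Y_Q=ZU$ be the polar decomposition, where $Z$ is diagonal.
Apply Lemma \ref{polar} to $Y_S$, to $U$ and to the basis vector $P_k$, and call the
resulting numbers $y(S)$ and $q(S)$. Put
\[
g=\sum_{s<t}A_s\zeta_i(Q)\lesssim\epsilon_0m_ts_l.
\]
We have $y(Q)=0$ and $\|A_tY(Q)-Y_Q\|_1\lesssim g$. Hence $A_ty(Q)\lesssim g$, and
the second inequality of Lemma \ref{polar} gives $A_tq(Q)\lesssim s_k+g$. The vector
$(\theta P_l,-\sigma_lP_l)$ belongs to the kernel of $U$, so the first inequality
gives
\[
|H_S(P_k,P_l)-\nu(S)H_Q(P_k,P_l)|\lesssim(y(S)q(S))^{1/2}.
\]
By the Cauchy--Schwarz inequality, applying $A_t$ to the left side gives at most
$C(g(s_k+g))^{1/2}$. Dividing by $(s_ks_l)^{1/2}$, we obtain \eqref{graded}. It
follows that $A_te^\sharp(Q)\lesssim\sqrt{\epsilon_0}$ for $t\le t_1$.

Let $S$ be a square $t_1$ generations below $Q$ with $\varphi_{Q'}(z_S)>0$. For
$1\le t\le t_1$, let $S^t$ be the ancestor of $S$ lying $t$ generations below $Q$,
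and put $S^0=Q$. The square $S^1$ meets $Q'$, so Lemma \ref{cauchy} (2) applies to
each consecutive pair.

For a unit vector $\xi\in\mathbb C^{r-2j}$, put
$p_\xi=\sum_{2j<l\le r}\xi_lp_l$ and $W=p_\xi(f)^2h$. Suppose that
\begin{equation}\label{isotropic}
p_\xi\in\cW_Q,\qquad\sum\xi_l^2=0,\qquad\Pi_SW=0.
\end{equation}
The first condition gives $\|W\|_Q\le\beta_{j+1}(Q)/\sigma_{r+1}\le e^\kappa$. The
second gives $[W]_{S^t}\lesssim e^\sharp(S^t)$. By the third condition and Lemma
\ref{cauchy} (2),
\[
B_S(p_\xi)\lesssim e'(S):=b^{-Mt_1}e^\kappa+\sum_{t<t_1}b^{-M(t_1-t)}e^\sharp(S^t).
\]

Now \eqref{isotropic} consists of $j$ linear and $M+3$ quadratic conditions. By
Lemma \ref{quadric}, it has $r-3j-M-3>\frac12(r-2j)$ orthonormal solutions. The
estimate $B_S(p_\xi)\lesssim e'(S)$ extends to the unit vectors of their span. This
span meets its complex conjugate, and hence contains a real unit vector $\xi$. For
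this vector, $H_S(p_\xi,p_\xi)=\nu(S)+O(e(S))$. Therefore
$\nu(S)\lesssim e(S)+e'(S)$.

We sum over $S$. Each $S^t$ lies in $\frac32Q$ and has $b^{2(t_1-t)}$ descendants in
the generation of $S$. Using \eqref{mutau}, we obtain
\[
\nu(Q')\le A_{t_1-1}\nu(Q')+C\epsilon_0
\lesssim b^{(2-M)t_1}e^\kappa+\sqrt{\epsilon_0}.
\]
Finally,
\begin{align*}
\tau(Q')&\le\big(\|H_{Q'}\|_1-\re\tr H_{Q'}\big)+\re\sum_{l>r}H_{Q'}(P_l,P_l)\\
&\lesssim\gamma_0(Q)+\big(\nu(Q')+e(Q')\big)\tau(Q).
\end{align*}
This is at most $b^{-M}\tau(Q)$ when $C_0$ is large and $\epsilon_0$ is small.
\end{proof}

\begin{proposition}\label{tausum}
For $\omega$ as in Theorem \ref{general},
\[
\sum_\cD\tau\omega\lesssim L+\sum_\cD a_j\exp(-\omega^{-1/4}).
\]
\end{proposition}

\begin{proof}
We always have $\tau(Q')\le4(\tau(Q)+\gamma_0(Q))$ for a child $Q'$ of $Q$. The
children of the squares covered by Lemma \ref{life} contribute at most
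$b^{-1}\sum\tau\omega$, which can be absorbed. It remains to sum $\tau\omega$ over
the squares with $0<\epsilon_0\tau<G$. If $\omega\le\kappa^{-4}$, we use
\eqref{Gsum}. Otherwise, the minimality of $\kappa$ gives
$\tau\lesssim a_j\exp(-\omega^{-1/4})$.
\end{proof}

\subsection{Flux of low rank}
For $R\in\cD$, take a Takagi basis $(P_l)$ of $H_R$, and let $\cS_R$ be the span of
the $P_l$ with $l>r$. The function
\[
d_R(Q)=\sum_{l\le r}\sigma_l(Q)-\re\sum_{l\le r}H_Q(P_l,P_l)
\]
is an excess with $d_R(R)=0$, and $\tau+d_R$ is the excess constructed for $\cS_R$
in Lemma \ref{pinch}. Put $x=\tau+\gamma$. By \eqref{excess},
\begin{equation}\label{bottom}
[P(f)^2h]_Q\lesssim\big(x(Q)+d_R(Q)\big)|P|^2\qquad(P\in\cS_R).
\end{equation}
We also define
\[
D(Q)=\Big(\prod_{i>j}\beta_i(Q)\Big)^{1/(N-j)}.
\]
If $\ell(S)=\ell(Q)/b$ and $2S\subset2Q$, then $B_S\le bB_Q$, and hence
$D(S)\le bD(Q)$.

\begin{lemma}\label{contract}
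There is $c_0>0$ such that, if $x(Q)\le c_0\beta_{N-r_1}(Q)$, then
$D(Q')\le b^{-M}D(Q)$ for every child $Q'$ of $Q$.
\end{lemma}

\begin{proof}
We may assume that $B_Q$ is positive definite. Intersect $\cS_Q$ with the span of
the eigenvectors of $B_Q$ with indices in $(j,N-r_1]$. By Lemma \ref{quadric}, this
space contains $N-j-2r_1$ polynomials $P$ that are orthonormal for $B_Q$ and satisfy
$\Pi_{Q'}(P(f)^2h)=0$. By \eqref{bottom} and Lemma \ref{cauchy} (2), they satisfy
\[
B_{Q'}(P)\le b^{-M-1}+Cc_0\le b^{-M-1/2}.
\]
Complete them to a $B_Q$-orthonormal basis of $\cW_Q$. The other $2r_1$ vectors
satisfy $B_{Q'}(P)\le b$. The product of the last $N-j$ eigenvalues of $B_{Q'}$ is
at most the determinant of its restriction to $\cW_Q$. By Hadamard's inequality and
the choice of $N$,
\[
\big(D(Q')/D(Q)\big)^{N-j}\le b^{-(M+1/2)(N-j-2r_1)+2r_1}=b^{-M(N-j)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
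Call $R$ a \emph{root} if $R\in\cD_0$ or $x(R)>c_0\beta_{N-r_1}(R)$. In both cases
$\beta_{N-r_1}(R)\lesssim x(R)$. The \emph{block} of $R$ consists of the squares for
which $R$ is the smallest root containing them. For $S\ne R$ in this block, put
\[
d(S)=\min\{d_R(S),D(\hat S)\},
\]
and put $d(R)=0$.

Let $Q=Q_0\subset Q_1\subset\dots\subset Q_t=R$ be consecutive squares of a block.
By Lemma \ref{quadric}, there is a unit vector $P\in\cS_R$ in the span of the last
$r_1+1$ eigenvectors of $B_R$ with $\Pi_Q(P(f)^2h)=0$. By Lemma \ref{cauchy} (2) and
\eqref{bottom},
\[
\beta_N(Q)\le B_Q(P)\lesssim\sum_{s=0}^tb^{-Ms}\big(x(Q_s)+d_R(Q_s)\big).
\]
Lemma \ref{contract} also gives $\beta_N(Q)\le D(Q)\le b^{1-Ms}D(\hat Q_s)$ for each
$s<t$. Hence we may replace $d_R$ by $d$ in the sum. Multiplying by $\omega(Q)$ and
summing, we get
\[
\sum_\cD a_n\omega\lesssim\sum_\cD(x+d)\,\omega.
\]
The sum of $x\omega$ is controlled by \eqref{gain} and Proposition \ref{tausum}.

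If $d(S)>0$, let $\kappa'(S)$ be the least positive integer with
$D(\hat S)\le e^{\kappa'}d(S)$. If $\omega(\hat S)>\kappa'(S)^{-4}$, then
$d(S)\lesssim a_j(\hat S)\exp(-\omega(\hat S)^{-1/4})$. Otherwise
$\omega(S)\lesssim\kappa'(S)^{-4}$. It therefore suffices to prove that
\begin{equation}\label{clock}
\sum_{\kappa'(S)=\kappa}d(S)\lesssim\kappa L\qquad(\kappa\ge1).
\end{equation}

Consider a finite family of these squares, lying in the block of $R$, whose
generations are congruent modulo $C_1\kappa$. Suppose that two members $S,S'$
satisfy $2S\cap2S'\ne\emptyset$ and $\ell(S)=b^{-t}\ell(S')$ with $t>0$. The
ancestor $S''$ of $S$ in the generation of $S'$ is not a root, and
$2S''\subset2\hat S'$. By Lemma \ref{contract},
\[
d(S)\le D(\hat S)\lesssim b^{-Mt}D(\hat S')\le b^{-Mt}e^\kappa d(S').
\]
Given $S'$ and $t\ge C_1\kappa$, there are $\lesssim b^{2t}$ such squares $S$. So if
$C_1$ is large, all such $S$ together carry at most half of the sum of $d$ over the
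family. Let $\mathcal A$ be the rest of the family. Its tents of different
generations have disjoint supports.

Let $\mathcal T$ consist of the squares $S'$ such that $\varphi_{S'}(z_S)>0$ and
$\ell(S)<\ell(S')\le\ell(R)$ for some $S\in\mathcal A$. Then $\mathcal T$ is
disjoint from $\mathcal A$. Expand $\varphi_R$ by \eqref{refine}, one generation at
a time, refining only the tents of $\mathcal T$. All coefficients are at most $1$,
and each $S\in\mathcal A$ receives its full coefficient $\varphi_R(z_S)\ge1/4$. By
\eqref{excess},
\[
\sum_{S\in\mathcal A}d_R(S)\le4\sum_{S'\in\mathcal T}\gamma_0(S').
\]
Each $S'\in\mathcal T$ meets a square of the same size in the block, so it is used
by at most nine blocks. Summing over the blocks and over the $C_1\kappa$ residue
classes, we obtain \eqref{clock}.
\end{proof}

\section{The estimate on a balanced quasicircle}

From now on, $\Gamma$ is balanced and $\Omega=\mathbb C\setminus E$. In this
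section, $f$ is still scalar and nonconstant with $|f|\le1$. Let $\cQ$ be the family
of $Q\in\cD$ such that $3Q$ meets $\Gamma$. It is closed under taking parents.

For $Q\in\cQ$, choose points $z_Q^\pm\in\Omega_\pm\cap CQ$ whose distances from
$\Gamma$ are comparable to $\ell(Q)$, with constants depending only on $\Gamma$. Let
$\Delta_Q^\pm$ be the closed disk with center $z_Q^\pm$ and radius
$\frac12\dist(z_Q^\pm,\Gamma)$. Put
\[
c_\pm(Q)=f(z_Q^\pm),\qquad
u_\pm(Q)=\log\frac8{\max_{\Delta_Q^\pm}|f-c_\pm(Q)|}>1.
\]
The two-constants theorem and \eqref{uniform} give
\begin{equation}\label{twoconst}
|f(z)-c_\pm(Q)|\le8\exp\big(-cs^Cu_\pm(Q)\big)
\end{equation}
whenever $z\in\Omega_\pm$ and
$\min\{\dist(z,\Gamma),\ell(Q)\}\ge s(|z-z_Q|+\ell(Q))$. In particular, for large
$b$ we have the Harnack inequality
\begin{equation}\label{harnack}
b^{-C}u_\pm(\hat Q)\le u_\pm(Q)\le b^Cu_\pm(\hat Q).
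\end{equation}
Since $f(\Delta_Q^\pm)$ is connected, every monic polynomial $P'$ of bounded degree
satisfies
\begin{equation}\label{remez}
\max_{\Delta_Q^\pm}|P'(f)|\ge\exp(-Cu_\pm(Q)).
\end{equation}

The following lemma allows us to divide by $P'(f)$. It is the only place where we
use that $\Gamma$ is balanced.

\begin{lemma}\label{domar}
There is $q\ge1$, depending only on the constants of $\Gamma$, with the following
property. Let $Q\in\cQ\setminus\cD_0$, let $P$ and $P'$ be monic polynomials of
bounded degree with zeros in $\overline{\mathbb D}$, and put
\[
\Xi=\|P(f)P'(f)h\|_{\hat Q}+\gamma(\hat Q).
\]
$(1)$ If $u\ge1$ and $\max_{\Delta_Q^\pm}|P'(f)|\ge e^{-u}$ for both signs, then
\[
B_Q(P)\lesssim\exp(Cu^q)\,\Xi.
\]
$(2)$ If $u_+(Q)\ge u_-(Q)$ and $P(w)=(w-c_+(Q))P_0(w)$, then
\[
B_Q(P)\lesssim\exp\big(Cu_-(Q)^q\big)\,\Xi
+\exp\big(-u_+(Q)^{1/q}\big)\|P_0(f)h\|_{\hat Q}.
\]
The same holds with the signs interchanged.
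\end{lemma}

\begin{proof}
We rescale so that $\ell(Q)=1$ and write $u_\pm=u_\pm(Q)$. In case (2), we put
$u=Cu_-$ with the constant of \eqref{remez}. Let $\Psi$ be the quasiconformal
extension of $G_+$, precomposed with a real affine map so that
$2Q\subset\Psi(\mathbb D)$ and $\Psi(4\mathbb D)\subset CQ$. As $b$ is large,
everything below takes place in $\frac54\hat Q$.

\emph{Step 1. A function with almost positive flux.}
Let $P^*$ be obtained from $P$ by conjugating its coefficients in a Takagi basis of
$H_{\hat Q}$. In this basis, $y(S)=\|H_S\|_1-\re\tr H_S$ is an excess vanishing at
$\hat Q$. Put
\[
W=(W_1,W_2)=\big(P(f)P^*(f)h,\ P(f)^2h\big),
\]
so that $|W|\lesssim|P(f)h|$. By \eqref{positive} and the invariance of the flux
under $A_t$,
\[
[W]_S\lesssim\re\Lambda_S(W_1)+Cy^\sharp(S).
\]
By \eqref{excess}, the sum of $y^\sharp$ over the squares of side $\rho$ in
$\frac32\hat Q$ is $\lesssim\rho^{-1/2}\gamma(\hat Q)$. Let $\chi$ be a sum of
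distinct tents of such squares, with support of diameter $d$. The sum of the
corresponding fluxes is $-\int W_1\dbar\chi$, so Lemma \ref{cauchy} (1) gives
\begin{equation}\label{maxpr}
\|\chi W\|_{L^{4/3}}\lesssim d^{1/2}\Big(\int|W\dbar\chi|+\rho^{-1/2}\Xi\Big).
\end{equation}

\emph{Step 2. Good intervals.}
For $k\ge0$, put
\[
x_k=3-\frac2{k+1},\quad t_k=2^k(C_0u)^{2/\varepsilon},\quad
N_k=\lceil t_k^{1+\varepsilon/4}\rceil,\quad F_k=\int_{\Psi(x_k\mathbb D)}|W|,
\]
where $C_0$ is a large constant. Fix $k$, and write $t=t_k$, $N=N_k$ and
$\lambda=t^{1-\varepsilon/4}$. In each of the intervals $[x_k,x_{k+1}]$ and
$[-x_{k+1},-x_k]$, choose $N$ intervals $J$ as in the definition of a balanced
curve.

The function $v=\log(2^{\deg P'}/|P'(f)|)$ is nonnegative and superharmonic on
$\Omega_\pm$. On both sides in case (1), and on $\Omega_-$ in case (2), there is a
point $z_0\in\Delta_Q^\pm$ with $v(z_0)\lesssim u$. We call these sides
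\emph{active}. We say that $J$ is \emph{good} if, on each active side, $v\le\lambda$
along some geodesic ray from $z_0$ to a point of $\Psi(J)$. The harmonic measure of
$\Psi(J)$ at $z_0$ is $\gtrsim(k+1)^{-C}N^{-2+\varepsilon}$. By Lemma \ref{super}
(1), the number of intervals that are not good is
\[
\lesssim(k+1)^CN^{2-\varepsilon}u/\lambda\lesssim(k+1)^Cu\,t^{-\varepsilon/2}N.
\]
Thus, if $C_0$ is large, each of the two families contains at least $N/2$ good
intervals.

For a good $J$, let $z_J$ be the image of its midpoint under $\Psi$. Let $V_J$ be a
disk with center $z_J$ and radius $d_J=c\diam\Psi(J)\ge N^{-C}$, contained in the
image of the disk with diameter $J$. Put
\[
Y_J=\{z\in\Psi(4\mathbb D):\dist(z,\Gamma)\ge(\log N)^{-4}(|z-z_J|+d_J)\}.
\]
On an active side, every point of $Y_J$ is within hyperbolic distance
$C\log\log N$ of a ray on which $v\le\lambda$. By Lemma \ref{super} (2), the part of
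$Y_J$ on that side where $v>t$ has area $\lesssim\exp(-t^{\varepsilon/8})$.

In case (1), put $X=\{v>t\}$ and $\mathcal E_k=e^t\Xi$. In case (2), we consider
only those $k$ with $N_k^{C_1}\le u_+$. Here $C_1$, depending only on $\Gamma$, is
so large that \eqref{twoconst} gives $|f-c_+|\lesssim\exp(-c\sqrt{u_+})$ on all the
sets $Y_J\cap\Omega_+$. We remove these sets from $\{v>t\}$ to obtain $X$, and we
put
\[
\mathcal E_k=e^t\Xi+\exp(-c\sqrt{u_+})\|P_0(f)h\|_{\hat Q}.
\]
In both cases, for good $J$,
\begin{equation}\label{bad}
\int_{\Psi(4\mathbb D)\setminus X}|W|\lesssim\mathcal E_k,\qquad
|X\cap Y_J|\lesssim\exp(-t^{\varepsilon/8}).
\end{equation}

\emph{Step 3. Decay across one closed curve.}
Let $Y\subset\Psi(3\mathbb D)$, and let $\rho\in[N^{-C},1]$ be a side length of the
grid. Suppose that $X\cap Y$ fills at most a fraction $\theta$ of every $2S$ with
$\ell(S)=\rho$. Apply H\"older's inequality and \eqref{maxpr} to each single tent.
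Together with \eqref{bad}, this gives
\begin{equation}\label{density}
\int_Y|W|\lesssim\theta^{1/4}\int_{Y'}|W|+N^C\mathcal E_k,
\end{equation}
where $Y'$ is the $3\rho$-neighborhood of $Y$.

We first use this for disks $Y\subset V_J$ with center $z_J$, taking $\rho$
comparable to $d_J(\log N)^{-2}$. By \eqref{porous} and \eqref{bad}, we may take
$\theta\lesssim(\log N)^{-c}$. So the first coefficient in \eqref{density} is at
most $1/2$ when $C_0$ is large. Iterating $c(\log N)^2$ times, we obtain
\begin{equation}\label{neck}
\int_{\frac12V_J}|W|\le2^{-c(\log N)^2}\int_{V_J}|W|+CN^C\mathcal E_k.
\end{equation}

Number the good intervals of each family in the order of increasing distance from
$0$. Let $J$ and $J'$ be the $i$-th ones, and let $D_i$ be the disk whose diameter
joins their midpoints. These disks increase and lie between $x_k\mathbb D$ and
$x_{k+1}\mathbb D$. The set $\Psi(D_{i+1})$ contains $V_J$, $V_{J'}$ and an
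$N^{-C}$-neighborhood of the curve $\Sigma=\Psi(\partial D_i)$. By quasisymmetry,
\[
\dist(z,\Gamma)\gtrsim\min\{|z-z_J|,|z-z_{J'}|\}\qquad(z\in\Sigma).
\]

Take $\rho$ comparable to $N^{-C'}$ with $C'$ large, and let $\chi$ be the sum of
the tents with $\ell(S)=\rho$ whose supports meet $\Psi(\overline{D_i})$. Then
$\dbar\chi$ is supported within $3\rho$ of $\Sigma$. Hence its support is covered by
$\frac12V_J$, $\frac12V_{J'}$ and $Y_J\cup Y_{J'}$. On the two disks we use
\eqref{neck}. On the rest of the support we use \eqref{density} with
$\theta\lesssim N^C\exp(-t^{\varepsilon/8})$. Both factors are smaller than any
power of $1/N$. Therefore \eqref{maxpr} gives
\[
\int_{\Psi(D_i)}|W|\le\frac12\int_{\Psi(D_{i+1})}|W|+CN^C\mathcal E_k.
\]
Iterating in $i$, we arrive at
\begin{equation}\label{recur}
F_k\le2^{-N_k/4}F_{k+1}+CN_k^C\mathcal E_k.
\end{equation}

\emph{Step 4. Conclusion.}
The numbers $F_k$ are bounded, and $B_Q(P)\le F_0$. Moreover,
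$2^{-N_k/4}N_{k+1}^Ce^{t_{k+1}}\le2^{-k}$ when $C_0$ is large. In case (1),
iteration of \eqref{recur} gives $F_0\lesssim e^{2t_0}\Xi$, as required.

In case (2), suppose first that $N_0^{C_1}>u_+$. Then $u_+\lesssim u_-^C$, and the
assertion follows from (1) and \eqref{remez} after increasing $q$. Otherwise, we
iterate \eqref{recur} up to the last admissible $k$. For this $k$ we have
$N_k\gtrsim u_+^{1/C_1}$, and we use $F_{k+1}\lesssim\|P_0(f)h\|_{\hat Q}$. This
gives (2) for any sufficiently large $q>\max\{C_1,2\}$.
\end{proof}

We now fix $b$. Put $p=4q$. By \eqref{harnack}, there is $M\ge4$, depending only on
the constants of $\Gamma$, such that $u_\pm(\hat Q)^p\le b^{M-3}u_\pm(Q)^p$ for all
large $b$. Let $n_1$ be the integer given by Theorem \ref{general} for $j=0$, and
$n_2$ the one for $j=2n_1+1$. We take $b$ large enough for both applications.

\begin{theorem}\label{two}
There is an integer $n$, depending only on the constants of $\Gamma$, with the
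following property. For every $s>0$, there are monic polynomials $p_Q$ $(Q\in\cQ)$
of degree at most $n$, with all zeros within distance $s$ of $\{c_+(Q),c_-(Q)\}$,
such that
\[
\sum_{Q\in\cQ}\|p_Q(f)h\|_Q\le C(s)L.
\]
\end{theorem}

\begin{proof}
The squares of $\cD_0$ contribute $O(L)$ to all sums, and we take $p_Q=1$ for them.
Put $u^*=\max\{u_+,u_-\}$ and $u_*=\min\{u_+,u_-\}$. We improve the weight in three
steps, and then move the zeros.

First, let $\omega=(C_2u^*)^{-p}$ on $\cQ$ and $\omega=0$ elsewhere. Apply Lemma
\ref{domar} (1) with $P=1$ and with $P'$ the square of an extremal polynomial for
$a_{n_1}(\hat Q)$. By \eqref{remez},
\[
a_0(Q)\exp(-\omega(Q)^{-1/4})\lesssim
\exp\big((C-C_2^q)u^*(Q)^q\big)\,(a_{n_1}+\gamma)(\hat Q).
\]
When $C_2$ is large, the exponential factor is an arbitrarily small multiple of
$\omega(\hat Q)$. Since $\sum a_{n_1}<\infty$, the resulting term in Theorem
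\ref{general} can be absorbed, and we obtain
\begin{equation}\label{stage1}
\sum_\cQ a_{n_1}(u^*)^{-p}\lesssim L.
\end{equation}

Second, let $\omega=(C_2u_*)^{-p}$ on $\cQ$ and $j=2n_1+1$. Apply Lemma \ref{domar}
(2), taking for $P_0$ and $P'$ the squares of extremal polynomials for
$a_{n_1}(\hat Q)$ and $a_{n_2}(\hat Q)$. This gives
\[
a_j(Q)\lesssim\exp\big(Cu_*(Q)^q\big)(a_{n_2}+\gamma)(\hat Q)
+\exp\big(-u^*(Q)^{1/q}\big)a_{n_1}(\hat Q).
\]
The last term is summable by \eqref{stage1} and \eqref{harnack}. Theorem
\ref{general} and the same absorption yield
\begin{equation}\label{stage2}
\sum_\cQ a_{n_2}u_*^{-p}\lesssim L.
\end{equation}

Third, let $P$ be extremal for $a_k(\hat Q)$, and put $W=P(f)^4h$. Lemma
\ref{pinch}, applied to the line spanned by $P^2$, gives
$[W]_{\hat Q}\lesssim(a_k+\gamma)(\hat Q)$. By Lemma \ref{cauchy} (1),
\[
\|W\|_{L^{4/3}(2Q)}\lesssim\ell(Q)^{1/2}(a_k+\gamma)(\hat Q).
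\]
We test $a_{2k+2}(Q)$ with $(w-c_+(Q))(w-c_-(Q))P(w)^2$. Let $c>0$ be small. Where
$\dist(z,\Gamma)\ge u_*^{-c}\ell(Q)$, one of the two linear factors is
$\lesssim\exp(-c\sqrt{u_*})$ at $w=f(z)$, by \eqref{twoconst}. On the rest of $2Q$,
we use \eqref{porous} and H\"older's inequality. Hence
\[
a_{2k+2}(Q)\lesssim u_*(Q)^{-c'}(a_k+\gamma)(\hat Q),
\]
where $c'>0$ depends only on $\Gamma$. Starting from \eqref{stage2} and applying
this $\lceil p/c'\rceil$ times, we find $n_3$ such that
$\sum_\cQ a_{n_3}\lesssim L$.

Finally, factor an extremal polynomial for $a_{n_3}(\hat Q)$ as $P_1P_2$, where
$P_1$ carries the zeros within distance $s$ of $\{c_+(Q),c_-(Q)\}$. Then
$|P_2(f(z_Q^\pm))|$ is bounded below in terms of $s$. Lemma \ref{domar} (1) with
$P=P_1^2$ and $P'=P_2^2$ gives
\[
\|P_1(f)^4h\|_Q\le C(s)(a_{n_3}+\gamma)(\hat Q).
\]
Thus $p_Q=P_1^4$ has the required properties.
\end{proof}

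If $f$ is constant, Theorem \ref{two} holds trivially with $p_Q(w)=w-f$.

\section{Solution of the Bezout equation}

In this section, we prove Theorem \ref{main}. Let $f=(f_1,\dots,f_m)$ satisfy
\eqref{data}. Distances in $\mathbb C^m$ are measured in the maximum norm, and
$w\cdot w'=\sum w_jw_j'$. The map $f$ takes its values in
$\mathcal K=\{w:\delta\le\max|w_j|\le1\}$.

\subsection{Duality}
It suffices to prove that
\begin{equation}\label{dual}
\Big|\int_\Omega k\Big|\lesssim L,\qquad
L=\sum_j\|f_jk-\dbar h_j\|_{L^1(\Omega)},
\end{equation}
for all $k\in L^1(\Omega)$ and $h_1,\dots,h_m\in C_c^\infty(\Omega)$. Indeed, the
Hahn--Banach theorem then gives bounded functions $g_j$ with
$\sum\int g_j(f_jk-\dbar h_j)=\int k$. This means that $\sum f_jg_j=1$ and
$\dbar g_j=0$.

Put $h_{ij}=f_ih_j-f_jh_i$ and $\mathbf h=(h_{ij})$. Since
\[
\dbar h_{ij}=f_i(\dbar h_j-f_jk)-f_j(\dbar h_i-f_ik),
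\]
we have $\int|\dbar\mathbf h|\lesssim L$. If $f\cdot\psi=1$ and $f\cdot\xi=0$, then
\begin{equation}\label{koszul}
\sum_j\xi_jh_j=\sum_{i,j}\psi_i\xi_jh_{ij}.
\end{equation}
We normalize the supports as in Section 3. For a bounded function $\psi$ on
$\mathcal K$, we now write
$\Lambda_Q(\psi)=-\int\psi(f)\mathbf h\,\dbar\varphi_Q$.

\subsection{Localization of the flux}
Put $\rho=\delta^2/(16m)$, $\eta=\rho/10$ and $s=\eta/100$. For $Q\in\cQ$, let
$Z_Q=\{f(z_Q^+),f(z_Q^-)\}$. We use the linear forms $\lambda(w)=(w_i+w_l)/2$, where
$i\le l$. They have the following property for every $t>0$.
\begin{equation}\label{forms}
\text{If }\dist(w,Z_Q)>3t,\text{ then }
\dist(\lambda(w),\lambda(Z_Q))>t\text{ for some }\lambda.
\end{equation}
Indeed, let $i$ and $l$ be coordinates in which $w$ is farther than $3t$ from the
first and from the second point of $Z_Q$. If neither $w_i$ nor $w_l$ has the
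required property, then $(w_i+w_l)/2$ has it.

Apply Theorem \ref{two} to each $\lambda\circ f$ and each $h_{ij}$, and multiply the
polynomials over $(i,j)$. We obtain monic polynomials in $\lambda(w)$, denoted by
$p_{Q,\lambda}(w)$, with zeros within $s/2$ of $\lambda(Z_Q)$, such that
\begin{equation}\label{asum}
a(Q)=\sum_\lambda\|p_{Q,\lambda}(f)\mathbf h\|_Q
\quad\text{satisfies}\quad\sum_\cQ a\lesssim L.
\end{equation}
Let $n$ be a bound for their degrees. By \eqref{forms}, the part of
$\|\mathbf h\|_Q$ coming from the set where $\dist(f,Z_Q)>3s$ is $\lesssim a(Q)$.

We identify $\Lambda_Q$ with the vector of its values on the monomials of degree
less than $2n$ in each variable. Let $|\Lambda_Q|$ be its Euclidean norm, whose gain
we include in $\gamma_0$. We call $\Lambda_Q/|\Lambda_Q|$ the \emph{direction} of
$Q$. For a polynomial $P$, let $|P\Lambda_Q|$ be the maximum of
$|\Lambda_Q(Pw^\alpha)|$ over the monomials of degree less than $n$ in each
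variable.

Let $U_i$ be the union of the two disks of radius $4s$ about the $i$-th coordinates
of the points of $Z_Q$, and put $U_Q=\prod U_i$. The components of $U_Q$ have
diameter at most $16s$.

\begin{lemma}\label{division}
Let $\psi$ be holomorphic on $U_Q$ with $|\psi|\lesssim1$, and zero elsewhere. For
every polynomial $P$ of bounded degree with bounded coefficients,
\[
|\Lambda_Q(P\psi)|\lesssim|P\Lambda_Q|+a(Q).
\]
\end{lemma}

\begin{proof}
Let $p_i=p_{Q,\lambda}$ for $\lambda=w_i$. Its zeros are at distance at least $3s$
from $\partial U_i$. By Hermite's integral formula, the remainder $R_i\psi$ of
division by $p_i$ in the variable $w_i$ has bounded coefficients. By the maximum
principle, $|\psi-R_i\psi|\lesssim|p_i|$ on $U_Q$. Hence $R=R_m\cdots R_1\psi$ is a
polynomial with bounded coefficients, of degree less than $n$ in each variable, and
$|\psi-R|\lesssim\sum|p_i|$ on $U_Q$. The same holds on
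$\mathcal K\setminus U_Q$, where $\sum|p_i|\gtrsim1$.
\end{proof}

We also note a consequence of \eqref{forms}. If $z\in Z_Q$ and $\dist(z,Z_S)>\eta$,
then for some $\lambda$,
\begin{equation}\label{below}
|p_{S,\lambda}|\gtrsim1\quad\text{on the component of }U_Q\text{ containing }z.
\end{equation}

Call $Q\in\cQ$ \emph{large} if $a(Q)<\epsilon_1|\Lambda_Q|$, where $\epsilon_1$ is a
small constant fixed by the next lemma.

\begin{lemma}\label{visible}
If $\epsilon_1$ is small, every large $Q$ has a point $c\in Z_Q$ with the following
property: $\dist(c,Z_S)\le\eta$ for every large $S$ whose direction is within
$\epsilon_1$ of that of $Q$.
\end{lemma}

\begin{proof}
Suppose not. For each $c\in Z_Q$, take a square $S$ violating the assertion, and let
$p_c=p_{S,\lambda}$ be given by \eqref{below}. Since
$|p_c\Lambda_S|\lesssim a(S)<\epsilon_1|\Lambda_S|$, we have
$|p_c\Lambda_Q|\lesssim\epsilon_1|\Lambda_Q|$. On the component of $U_Q$ containing
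$c$, a monomial is the product of $p_c$ and a bounded holomorphic function. Outside
these components, it contributes $O(a(Q))$ to the flux. Lemma \ref{division} now
gives $|\Lambda_Q|\lesssim\epsilon_1|\Lambda_Q|$, a contradiction.
\end{proof}

\subsection{Choice of local solutions}
For $c\in\mathcal K$, the map $\psi^c(w)=\bar c/(\bar c\cdot w)$ is holomorphic and
bounded within distance $8\rho$ of $c$, and $w\cdot\psi^c=1$. We patch these maps
with $\psi^0(w)=\bar w/(\bar w\cdot w)$. For $c,c'\in\mathcal K$, this gives a map
$\psi[c,c']$, uniformly bounded in $C^1$ near $\mathcal K$, such that
\begin{itemize}
\item $w\cdot\psi[c,c'](w)=1$;
\item $\psi[c,c']=\psi^c$ within distance $\rho$ of $c$;
\item $\psi[c,c']$ is holomorphic within distance $\rho$ of $c'$.
\end{itemize}
Near $c'$, we use $\psi^c$ if $\dist(c,c')\le4\rho$, and $\psi^{c'}$ otherwise.

A \emph{node} is a sequence $v=(Q_0,\dots,Q_l)$ with $Q_i\in\cD_i$, with
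$Q_i\in\cQ$ for $i<l$, and with
\[
\pi_v=\prod_{i=1}^l\varphi_{Q_{i-1}}(z_{Q_i})>0.
\]
We require $l\le l_0$, where $b^{-l_0}$ is smaller than the distance from the
supports of the $h_j$ to $\partial\Omega$. The node is \emph{initial} if $l=0$. It
is a \emph{leaf} if $Q_l\notin\cQ$ or $l=l_0$. Its parent $\hat v$ is obtained by
deleting $Q_l$. Quantities attached to $Q_l$ are written $Z_v$, $\Lambda_v$, $a(v)$
and so on, and we put $\phi_v=\pi_v\varphi_{Q_l}$.

By \eqref{refine}, $\phi_v$ is the sum of the corresponding functions of its
children unless $v$ is a leaf. So the functions of the leaves sum to $1$. The
weights $\pi_v$ of the nodes ending at a given square sum to at most $1$. Hence
\begin{equation}\label{nodesum}
\sum_{v\text{ not a leaf}}\pi_v\big(a(v)+\gamma_0(v)\big)\lesssim L.
\end{equation}
Let $\mathcal V$ be a set of pairwise incomparable descendants of a node $u$. By
\eqref{excess}, every excess $y$ satisfies
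\begin{equation}\label{stop}
\sum_{v\in\mathcal V}\pi_vy(v)\le\pi_uy(u)+\sum_{v'}\pi_{v'}\gamma_0(v'),
\end{equation}
where $v'$ runs over the nodes on the paths from $u$ to $\mathcal V$, excluding
$\mathcal V$.

To each node $v$ that is not a leaf, we assign points $c_v,c_v'$ by induction, and
we put $\psi_v=\psi[c_v,c_v']$.
\begin{enumerate}
\item We call $v$ \emph{primary} if it is initial, or if $v$ or $\hat v$ is not
large, or if its direction differs by more than $\epsilon_1$ from that of its last
primary ancestor. We then take $\{c_v,c_v'\}=Z_v$. If $v$ is large, $c_v$ is the
point given by Lemma \ref{visible}.
\item If $v$ is not primary, we put $c_v=c_{\hat v}$. By Lemma \ref{visible}, one
point of $Z_v$ is within $\eta$ of $c_v$. If the other point is farther than $2\eta$
from both $c_v$ and $c'_{\hat v}$, we take it as $c_v'$ and call $v$
\emph{secondary}. Otherwise we put $c_v'=c'_{\hat v}$.
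\end{enumerate}
In all cases, $Z_v$ lies within $2\eta$ of $\{c_v,c_v'\}$. For an initial node we
put $\psi_{\hat v}=\psi^0$, and for a leaf we put $\psi_v=\psi_{\hat v}$.

\begin{proof}[Proof of Theorem \ref{main}]
The function $g=\sum_{\rm leaves}\phi_v\,\psi_v(f)$ is bounded and satisfies
$f\cdot g=1$. Hence $\int k=\sum\int g_j\dbar h_j+O(L)$. By telescoping,
\[
\dbar g=\sum_{\rm leaves}\phi_v\,\dbar(\psi_v\circ f)
+\sum_v\dbar\phi_v\,(\psi_v-\psi_{\hat v})(f).
\]
Every term $\xi$ on the right satisfies $f\cdot\xi=0$. By \eqref{koszul}, it
suffices to show that the two sums
\begin{equation}\label{twosums}
\sum_{\rm leaves}\int\phi_v\,|\dbar(\psi_v\circ f)|\,|\mathbf h|,\qquad
\sum_v\pi_v|\Lambda_v(\zeta_v)|
\end{equation}
are $\lesssim L$, where $\zeta_v=(\psi_v)_i(\psi_v-\psi_{\hat v})_j$ for fixed $i$
and $j$.

On the support of the integrand of a leaf with last square $Q$, we have
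$|f'|\lesssim1/\ell(Q)$. The initial nodes therefore contribute
$\lesssim\int|\mathbf h|\lesssim L$ to both sums. For any other leaf, the integrand
vanishes where $\dist(f,Z_{\hat v})\le3s$, so the integral is
$\lesssim\pi_va(\hat v)$. Thus the first sum is $\lesssim L$ by \eqref{nodesum}.

Only primary and secondary nodes contribute to the second sum. Let $\tilde\zeta_v$
equal $\zeta_v$ on those components of $U_v$ that contain a point within $3s$ of
both $Z_v$ and $Z_{\hat v}$, and let it vanish elsewhere. Both $\psi_v$ and
$\psi_{\hat v}$ are holomorphic on these components. Replacing $\zeta_v$ by
$\tilde\zeta_v$ changes the flux by $O(a(v)+a(\hat v))$, which is summable by
\eqref{nodesum}.

For primary $v$, Lemma \ref{division} gives
$|\Lambda_v(\tilde\zeta_v)|\lesssim|\Lambda_v|+a(v)$. If $v$ is not large, then
$|\Lambda_v|\lesssim a(v)$. If $\hat v$ is not large, then
$\pi_v|\Lambda_v|\lesssim\pi_{\hat v}(a(\hat v)+\gamma_0(\hat v))$. In the remaining
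case, let $u$ be the last primary ancestor of $v$ and let $e$ be its direction. The
excess $y=|\Lambda|-\re\langle\Lambda,e\rangle$ vanishes at $u$, and
$y(v)\ge\frac12\epsilon_1^2|\Lambda_v|$. We apply \eqref{stop} for each $u$. The
sets of nodes $v'$ belonging to different $u$ are disjoint, so the primary nodes
contribute $\lesssim L$.

Now let $v$ be secondary, and let $u$ be its last ancestor that is primary or
secondary. The set $Z_u$ consists of $c'_{\hat v}$ and a point within $\eta$ of
$c_v$. Hence $\dist(c_v',Z_u)>\eta$. Since $\psi_v=\psi_{\hat v}$ within distance
$\rho$ of $c_v$, the function $\tilde\zeta_v$ is supported on the component of $U_v$
containing $c_v'$. By \eqref{below} and Lemma \ref{division},
\[
|\Lambda_v(\tilde\zeta_v)|\lesssim\sum_\lambda|p_{u,\lambda}^2\Lambda_v|+a(v).
\]
For each $h_{ij}$, apply Lemma \ref{pinch} with $N=2n$ to the span of the
polynomials $p_{u,\lambda}w^\alpha$, where $w^\alpha$ has degree less than $n$ in
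each variable. This bounds $|p_{u,\lambda}^2\Lambda_v|$ by a constant times a sum of
excesses $y(v)$, which depend only on $u$ and satisfy $y(u)\lesssim a(u)$. By
\eqref{stop} and \eqref{nodesum}, the secondary nodes also contribute $\lesssim L$.
This bounds both sums in \eqref{twosums} and proves \eqref{dual}.
\end{proof}

\begin{remark}
The exponent $2$ in the definition of a balanced curve comes from Step 2 of Lemma
\ref{domar}. To overcome a factor $e^t$, we need more than $t$ arcs that are
accessible from both sides, while a set of harmonic measure about $1/t$ may be
blocked on each side. All other steps apply to every quasicircle. Hence a proof of
Lemma \ref{domar} without this hypothesis would extend Theorem \ref{main} to all of
$T$.
\end{remark}

\end{document}
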